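\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Cx}{\mathbb C}
\newcommand{\e}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\sg}{\sigma}
\newcommand{\ii}{\mathrm i}
\newcommand{\be}{\mathbf e}
\newcommand{\one}{\mathbf 1}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cZ}{\mathcal Z}
\DeclareMathOperator{\meas}{meas}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{proposition}{Proposition}
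\newtheorem*{corollary}{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\begin{document}

\title[Superpositions of cnoidal waves]
{Quasi-periodic superpositions of cnoidal waves for the equation
$v_{tt}-v_{xx}+v^3=f(v)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct small amplitude, analytic, quasi-periodic solutions with any number of frequencies for the completely resonant equation $v_{tt}-v_{xx}=-v^3+\mathcal O(v^4)$, with periodic boundary conditions and, for odd nonlinearities, with Dirichlet boundary conditions. At leading order they are sums of cnoidal waves of comparable size, and their frequencies fill sets of positive measure. In particular, the two-frequency solutions that Procesi and Baldi found for sets of frequencies of measure zero exist for sets of asymptotically full measure, and for any ratio between the two amplitudes.
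\end{abstract}

\keywords{Nonlinear wave equation, complete resonance, quasi-periodic solutions, small divisors, multiscale analysis}
\subjclass[2020]{35L05, 35B15, 37K55}

\maketitle

\section{Introduction}

We study the one-dimensional wave equation
\begin{equation}\label{nlw}
v_{tt}-v_{xx}=-v^3+f(v),\qquad v(t,x)=v(t,x+2\pi),
\end{equation}
with $f$ real analytic near the origin and $f(v)=\mathcal O(v^4)$. When $f$ is odd we also consider the Dirichlet conditions
\begin{equation}\label{dir}
v(t,0)=v(t,\pi)=0 .
\end{equation}
The problem is completely resonant: all the linear frequencies are integers, and there is no mass or potential with which to move them.

Procesi \cite{Pro} found quasi-periodic solutions of \eqref{nlw} made of two waves traveling in opposite directions, for odd $f$. Baldi \cite{Bal} removed the parity assumption and found a second family,
\begin{equation}\label{baldi}
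v(t,x)=\e\,u\big(\e t,\,(1+b\e^2)t+x\big),
\end{equation}
with $b$ close to $1/2$. Both papers avoid small divisors by using badly approximable numbers, so the frequencies form a set of measure zero. The same holds for the forced problem in \cite{BPr}. Yuan \cite{Yuan} obtained tori of any dimension for \eqref{nlw} by KAM theory. They lie near a solution independent of $x$, and there is no nonzero solution of this kind under \eqref{dir}. For the Dirichlet problem, positive measure results are known for time-periodic solutions \cite{GMP,BB06}. See \cite{Sil} for a recent account of the literature.

We look for solutions
\begin{equation}\label{ansatz}
v(t,x)=\e\Big[\sum_{i=1}^n r_i(\om_it+j_ix)+\text{small terms}\Big],
\qquad \om_i=\sqrt{j_i^2+\e^2\la_i}\,,
\end{equation}
where the $r_i$ are cnoidal waves, all of size one. The parameter $\la$ ranges in any compact subset of an explicit open cone, which covers all ratios between the amplitudes. We prove the following results.
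\begin{enumerate}
\item For every $f$, and for two or three wave numbers chosen in $\{-1,0,1\}$, such solutions exist for all $\la$ outside a set of measure $\mathcal O(\e^A)$, with $A$ arbitrary. This includes the families of \cite{Pro,Bal}. For \eqref{baldi} it gives asymptotically full measure on the whole interval $\pi/12<b<3/\pi$, at whose endpoints one of the two waves vanishes.
\item For every $f$ and every $n$ they exist for a set of $\la$ of nearly full measure, if the wave numbers are sufficiently lacunary. For odd $f$ the wave numbers are independent of $\e$.
\item For odd $f$ and every $n$, the same holds for the Dirichlet problem, with standing waves in place of traveling waves.
\end{enumerate}
The precise statements are Theorem \ref{T1} (end of section 5) and Theorem \ref{T2} (section 6). To our knowledge, Theorem \ref{T2} gives the first solutions of the Dirichlet problem with more than one independent frequency, even for $f=0$.

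Two restrictions remain. Waves traveling in the same direction must have widely separated wave numbers. If there are two such waves and $f$ is not odd, we must let the wave numbers grow like a power of $\log(1/\e)$; the solutions still tend to zero with all their derivatives. We make no claim about stability.

The starting point is that two waves interact weakly, even when they travel in the same direction, if the ratio of their wave numbers is large. Each wave then feels only the mean squares of the others (section 2). In section 3 we solve the resulting bifurcation equation by Jacobi functions, as is done in \cite{Pro,Bal} for two equal waves, and prove non-degeneracy for all numbers of waves and all amplitudes. Section 4 gives an approximate solution, and section 5 corrects it to an exact one.

The small divisors are treated in the appendices by a multiscale analysis in the tradition of Craig and Wayne \cite{CW}, Bourgain \cite{Bou}, and Berti and Bolle \cite{BB12}. The combination of a sublinear count of resonant sites with a Cartan-type estimate comes from \cite{BGS,Bou}. Here, however, the potential in the linearized operator is not small, so the induction cannot start from a Neumann series. We start it in Appendix A, by bringing the spectral parameter from the complex plane down to the real axis. In Appendix B the resonant sites are counted by divided differences, a classical tool for integer points near a curve \cite{Hux}. Lacunary sets of modes were used, for a different purpose, in \cite{BGR}.

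\section{The functional setting}

We fix $n\ge2$, $A\ge1$ and a compact set $\cK\subset(0,\infty)^n$ of parameters $\la$. The letters $C,c$, and the constants implicit in $\mathcal O$ and $\asymp$, depend only on $n,A,\cK,f$. The number $R$ is always large in terms of these data.

The wave numbers are integers $j_1<\dots<j_n$, and $\om$ is given by \eqref{ansatz}. We call $j$ \emph{lacunary} if
\begin{equation}\label{lac}
j_1\ge1,\qquad j_{i+1}\ge R\,j_i^2,\qquad j_n\le R^A .
\end{equation}
An example is $j_i=R^{2^{i-1}-1}$, with $R$ an odd integer and $A\ge2^{n-1}$. We treat four cases together.
\begin{itemize}
\item[(a)] $f$ is arbitrary, $j_i\in\{-1,0,1\}$, and $\e=1/R$.
\item[(b)] $f$ is arbitrary, $j$ is lacunary, and $\exp(-R^{c_*})\le\e\le1/R$. The constant $c_*>0$ is fixed in section 5.
\item[(c)] $f$ is odd, $j$ is lacunary, all the $j_i$ are odd, and $0<\e\le1/R$.
\item[(d)] As in (c), with the boundary conditions \eqref{dir}.
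\end{itemize}

Let $e_1,\dots,e_n$ be the standard basis of $\Z^n$. Let $\Gamma\subset\Z^n\times\Z$ be the group generated by the $d=n$ vectors $(e_i,j_i)$ in cases (a)--(c), and by the $d=2n$ vectors $(e_i,\pm j_i)$ in case (d). We write $\ell=(\nu_\ell,k_\ell)$ and call $k_\ell$ the \emph{momentum} of $\ell$. The generators, ordered by increasing momentum, are $\be_1,\dots,\be_d$. Set
\[
|\ell|=\min\Big\{\sum|y_i| : \ell=\sum y_i\be_i,\ y_i\in\Z\Big\},\qquad |\nu|=\sum|\nu_i| .
\]
Then $|k_\ell|\le R^A|\ell|$ and $|\nu_\ell|\le|\ell|$; the latter is an equality in cases (a)--(c).

We work in the Banach algebra $\cA_\sg$ of the series
\[
u=\sum_{\ell\in\Gamma}\hat u_\ell\,e^{\ii(\om\cdot\nu_\ell\,t+k_\ell x)},\qquad
\|u\|_\sg=\sum_\ell|\hat u_\ell|\,e^{\sg|\ell|}<\infty,
\]
which we identify with their sequences of coefficients. We put $\av u=\hat u_0$, and denote by $\Pi_N$ the restriction to $|\ell|\le N$. For $v=\e u$, equation \eqref{nlw} becomes
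\begin{equation}\label{F}
F(u):=qu-G(u)=0,\qquad G(u)=u^3-\e^{-3}f(\e u).
\end{equation}
Here $q$ is the diagonal operator with entries
\[
q_\ell=Q(\theta_\ell,k_\ell),\qquad \theta_\ell=\e^{-2}\,\om\cdot\nu_\ell,\qquad
Q(\theta,k)=\e^2\theta^2-\e^{-2}k^2 .
\]
On any fixed ball of $\cA_\sg$ the map $G$ is holomorphic, and $G(u)=u^3+\mathcal O(\e)$.

A momentum is \emph{admissible} if it is an integer in cases (a), (b), and an odd integer in cases (c), (d). A \emph{site} is an element of $\Gamma$ with admissible momentum. We say that $u$ is \emph{symmetric} if it is supported on sites, $\hat u_{-\ell}=\hat u_\ell$, and, in case (d), $\hat u_{(\nu,-k)}=-\hat u_{(\nu,k)}$. The map $F$ preserves symmetry. The differences of sites form a subgroup $\Gamma_0$, and we put
\[
\Lambda_L=\{y\in\Gamma_0:|y|\le L\}.
\]
If $u$ is symmetric, then $G'(u)$ is supported in $\Gamma_0$.

The symbol factors as $q_\ell=\e^{-2}a(\ell)b(\ell)$, where
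\[
a(\ell)=\om\cdot\nu_\ell+k_\ell,\qquad b(\ell)=\om\cdot\nu_\ell-k_\ell .
\]
Let $a_i=a(\be_i)$ and $b_i=b(\be_i)$. Then $a_ib_i=\e^2\tilde\la_i$, where $\tilde\la=\la$ in cases (a)--(c) and $\tilde\la=(\la_n,\dots,\la_1,\la_1,\dots,\la_n)$ in case (d). In particular $q_{m\be_i}=\tilde\la_im^2$.

\begin{lemma}\label{Llac}
\emph{(i)} Let $\la$ be in a small complex neighborhood of $\cK$, and let $y=\sum y_i\be_i$ with $0<\sum|y_i|\le R^{2/3}$. Let $i_-$ and $i_+$ be the first and the last index with $y_i\ne0$. Then
\[
|a(y)|\asymp|y_{i_+}a_{i_+}|,\qquad |b(y)|\asymp|y_{i_-}b_{i_-}| .
\]
In particular $y\neq0$, and $|q_y|\ge cR$ if $i_-<i_+$.

\emph{(ii)} For every constant $C_0$ there is a constant $M_0$ such that, for all $\la\in\cK$ and $\theta,k\in\R$, at most $M_0$ elements $y$ with $|y|\le R^{1/2}$ satisfy $|Q(\theta+\theta_y,k+k_y)|\le C_0$.
\end{lemma}

\begin{proof}
A generator of momentum $k$ has $|a|\asymp k$ if $k>0$, $|a|\asymp\e$ if $k=0$, and $|a|\asymp\e^2/|k|$ if $k<0$. Hence $|a_{i+1}|\ge cR|a_i|$ and $|b_i|\ge cR|b_{i+1}|$, which gives (i).

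For each $y$ in (ii) there is $t>0$ with
\[
|\e^2\theta+k+a(y)|\le\sqrt{C_0}\,t,\qquad |\e^2\theta-k+b(y)|\le\sqrt{C_0}\,\e^2/t .
\]
The points $\sqrt{a_ia_{i+1}}$ cut $(0,\infty)$ into $d$ intervals. Suppose that $y$ and $y'$ both have $t$ in the $i$-th interval. Then $|a(y-y')|\le CR^{-1/2}a_{i+1}$ if $i<d$, and $|b(y-y')|\le CR^{-1/2}b_{i-1}$ if $i>1$. By (i), $y-y'\in\Z\be_i$. Along a line parallel to $\be_i$, the function $Q$ is a quadratic polynomial with leading coefficient $\tilde\la_i$. Its modulus is at most $C_0$ at a bounded number of integers.
\end{proof}

\section{The bifurcation equation}

By Lemma \ref{Llac}(i), only the harmonics $m\be_i$ survive as $R\to\infty$. Let $\cZ$ be the space of even functions on $\T^d$ of the form $h_0+\sum h_i(\varphi_i)$, with $h_0$ constant and $\av{h_i}=0$, and let $\Pi_\cZ$ be the orthogonal projection onto it. The limit of \eqref{F} is
\begin{equation}\label{bif}
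\sum_{i=1}^d\la_i\,\partial_{\varphi_i}^2u+\Pi_\cZ(u^3)=0,\qquad u\in\cZ .
\end{equation}
In this section we write $\la$ for $\tilde\la$. We call $r$ \emph{antiperiodic} if $r(\xi+\pi)=-r(\xi)$. For $u=\sum r_i(\varphi_i)$ with antiperiodic $r_i$, equation \eqref{bif} reads
\begin{equation}\label{mean}
\la_ir_i''+r_i^3+\kappa_ir_i=0,\qquad \kappa_i=3\sum_{l\ne i}\av{r_l^2}.
\end{equation}

\begin{lemma}\label{Lbif}
For every $d\ge2$ there is an open cone $\cP_d\subset(0,\infty)^d$, invariant under permutations and containing $(1,\dots,1)$, on which \eqref{mean} has a solution with all the $r_i$ nonzero, even and antiperiodic. The $r_i$ are analytic in $(\xi,\la)$, and
\[
\mu(\la)=3\sum_i\av{r_i^2}
\]
is homogeneous of degree one. The vector $(\av{r_i^2})_i$ takes every value in $(0,\infty)^d$. Moreover $\cP_2=\{\la:\pi/6<\la_2/\la_1<6/\pi\}$.
\end{lemma}

\begin{proof}
For $0<m<1/2$ let $K(m),E(m)$ be the complete elliptic integrals, and put $Y=E-(1-m)K$. We use the classical relations (see \cite[Chapters 16, 17]{AS})
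\[
0<Y\le mK,\qquad \dot K=\frac{Y}{2m(1-m)},\qquad \dot Y=\frac K2,\qquad (KY)\big|_{m=1/2}=\frac\pi4 ,
\]
where the dot is $d/dm$; the last one is Legendre's relation. The function
\[
\beta_m(\xi)=\sqrt{2m}\,\frac{2K}{\pi}\,\mathrm{cn}\Big(\frac{2K}{\pi}\xi,m\Big)
\]
is even and antiperiodic, and
\[
\beta_m''+\beta_m^3+\kappa(m)\beta_m=0,\qquad
\kappa(m)=\frac4{\pi^2}(1-2m)K^2,\qquad \av{\beta_m^2}=\frac8{\pi^2}KY .
\]
Put $\Theta=\kappa+3\av{\beta_m^2}$. Then
\begin{equation}\label{mono}
\begin{split}
\dot\kappa&=\frac{8K}{\pi^2}\big((1-2m)\dot K-K\big)<0,\\
\dot\Theta&=\frac4{\pi^2}\Big(K^2+2\dot K\big((1-2m)K+3Y\big)\Big)>0 .
\end{split}
\end{equation}
Thus $\kappa$ decreases from $1$ to $0$, and $\Theta$ increases from $1$ to $6/\pi$. The relation $X(\Theta(m))=1-\kappa(m)/\Theta(m)$ defines an increasing analytic diffeomorphism $X:(1,6/\pi)\to(0,1)$.

The functions $r_i=\sqrt{\la_i}\,\beta_{m_i}$ solve \eqref{mean} if and only if $\la_i\Theta(m_i)=\mu$ for all $i$, where $\mu=3\sum\av{r_l^2}$. Since $\la_i\Theta(m_i)=\mu$ gives $3\av{r_i^2}=\mu X(\mu/\la_i)$, the system reduces to the scalar equation
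\begin{equation}\label{cone}
\sum_{i=1}^dX(\mu/\la_i)=1 .
\end{equation}
Let $\cP_d$ be the set of $\la$ for which \eqref{cone} has a solution $\mu$. As $X'>0$, this set is open, and $\mu$ is unique, analytic and homogeneous. The points of $\cP_d$ are $\la_i=\mu/X^{-1}(x_i)$, with $\mu>0$, $x_i>0$ and $\sum x_i=1$. The remaining claims follow from this parametrization.
\end{proof}

\begin{lemma}\label{Lnondeg}
For every $\la\in\cP_d$, the linearization of \eqref{bif} at $\sum r_i(\varphi_i)$ is injective on $\cZ$.
\end{lemma}

\begin{proof}
The operator $\cL_i=\la_i\partial_\xi^2+3r_i^2+\kappa_i$ is injective on even $2\pi$-periodic functions. Indeed, keep $\la_i,\kappa_i$ fixed and consider the even solution of the differential equation in \eqref{mean} with amplitude $\rho$. Its period is
\[
4\sqrt{\la_i}\int_0^{\pi/2}\big(\kappa_i+\tfrac12\rho^2(1+\sin^2\vartheta)\big)^{-1/2}d\vartheta ,
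\]
which has negative derivative in $\rho$. So the $\rho$-derivative of this solution, which spans the even solutions of $\cL_ih=0$, is not periodic.

The linearized operator commutes with the translation by $(\pi,\dots,\pi)$. We may therefore treat antiperiodic and $\pi$-periodic elements of its kernel separately.

Let $h=\sum h_i$ be antiperiodic, and put $t_i=\av{r_ih_i}$, $t=\sum t_i$. The equations are $\cL_ih_i=-6(t-t_i)r_i$. Differentiation in $m$ gives $\cL_i\dot r_i=-\la_i\dot\kappa(m_i)r_i$. Hence, by \eqref{mono},
\[
p_i:=6\av{r_i\,\cL_i^{-1}r_i}=1-\frac{\dot\Theta(m_i)}{\dot\kappa(m_i)}>1 .
\]
We obtain $t_i=-p_i(t-t_i)$, that is, $t_i=t\,p_i/(p_i-1)$. Each factor $p_i/(p_i-1)$ exceeds $1$, so summing over $i$ gives $t=0$. Then $t_i=0$ and $h=0$.

Let $h=h_0+\sum h_i$ be $\pi$-periodic, and put $w_i=r_i^2-\av{r_i^2}$. The equations say that each $\cL_i(h_0+h_i)$ is constant, and that
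\begin{equation}\label{Ceq}
\mu h_0+3\sum_i\av{w_ih_i}=0 .
\end{equation}
By \eqref{mean},
\[
\cL_i(r_i^2+\kappa_i)=2\la_i(r_i')^2+r_i^4+2\kappa_ir_i^2+\kappa_i^2,
\]
and this is constant by conservation of energy. Since $\cL_i$ is injective, $h_0+h_i$ is a multiple of $r_i^2+\kappa_i$. Taking averages, we find $h_i=h_0w_i/(\av{r_i^2}+\kappa_i)$. The left side of \eqref{Ceq} is then $h_0$ times a positive number. So $h_0=0$ and $h=0$.
\end{proof}

\section{The first approximation}

From now on $\tilde\la\in\cP_d$ for all $\la\in\cK$. Enlarging $\cK$, we assume that it is a finite union of dyadic cubes. Let $\bar u=\sum\pm r_i(\varphi_i)$, where the minus sign is taken only in case (d), for the generators of negative momentum. A change of sign is a translation by $\pi$, so Lemmas \ref{Lbif} and \ref{Lnondeg} apply to $\bar u$.

The map $\Z^d\to\Gamma$, $y\mapsto\sum y_i\be_i$, induces an algebra homomorphism of norm one from $\cA_\sg(\Z^d)$ to $\cA_\sg$. Through it we regard $\bar u$ as a symmetric series on $\Gamma$. We fix $\sg>0$ such that $\la\mapsto\bar u\in\cA_{3\sg}(\Z^d)$ is holomorphic near $\cK$, and we put
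\[
N_0=R^{1/2}.
\]

\begin{lemma}\label{Lfirst}
There are a constant $\rho_0>0$ and a finitely supported symmetric $u_0(\la)$, holomorphic in the complex $\rho_0$-neighborhood of $\cK$ and real for real $\la$, such that
\[
\|u_0-\bar u\|_{3\sg}\le C/R,\qquad \|F(u_0)\|_{2\sg}\le Ce^{-\sg N_0}.
\]
For $\la\in\cK$ there is a real linear operator $\cG_0$, from symmetric series supported in $|\ell|\le N_0$ to symmetric series supported in $|\ell|\le2N_0$, such that
\[
\|\cG_0h\|_{\sg'}\le C\|h\|_{\sg'},\qquad
\|F'(u_0)\cG_0h-h\|_{\sg'}\le\tfrac18\|h\|_{\sg'}\qquad(\sg\le\sg'\le2\sg).
\]
\end{lemma}

\begin{proof}
We work with even sequences on $\Z^d$ and then pass to $\Gamma$. This is legitimate because, by Lemma \ref{Llac}, the map $\Z^d\to\Gamma$ is injective and preserves $|\cdot|$ on the ball of radius $2N_0$.

Let $\cD_R=(q+\Pi_0)^{-1}\Pi_{2N_0}$. Let $\cD$ be the diagonal operator with entries $1$ at the origin, $1/(\tilde\la_im^2)$ at $m\be_i$ for $m\ne0$, and $0$ elsewhere. It is compact, and $\|\cD_R-\cD\|\le C/R$ by Lemma \ref{Llac}. The equation $\Pi_{2N_0}F(u)=0$, for $u=\Pi_{2N_0}u$, can be written as
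\[
u=\cD_R\big(G(u)+\Pi_0u\big).
\]
This is an $\mathcal O(1/R)$ perturbation of $u=\cD(u^3+\Pi_0u)$, which is \eqref{bif}. By Lemma \ref{Lnondeg} and the Fredholm alternative, $I-\cD(3\bar u^2+\Pi_0)$ is invertible for the weights $\sg$ and $3\sg$, uniformly for $\la$ near $\cK$. H\"older's inequality, applied to each column, bounds the inverse for the intermediate weights. The contraction theorem gives $u_0$, which is symmetric and real by uniqueness. The error is $F(u_0)=-(I-\Pi_{2N_0})G(u_0)$.

Set $\cG_0=\big(I-\cD_R(G'(u_0)+\Pi_0)\big)^{-1}\cD_R$. Then
\[
F'(u_0)\cG_0h-h=-(I-\Pi_{2N_0})\,G'(u_0)\,\cG_0h .
\]
Its $\sg'$-norm is at most $Ce^{-2(3\sg-\sg')N_0}\|h\|_{3\sg}\le Ce^{-\sg N_0}\|h\|_{\sg'}$.
\end{proof}

We fix a constant $C_V\ge1$ with $\|G'(u_0)\|_{3\sg}\le C_V-1$.

\section{The iteration}

Put $\tau=n+1$ and $\gamma=R^{-2A-1}$. We call $\la\in\cK$ \emph{Diophantine} if
\begin{equation}\label{dioph}
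|\om\cdot\nu-k|\ge\e^2\gamma|\nu|^{-\tau}\qquad\forall\,\nu\in\Z^n\setminus\{0\},\ k\in\Z .
\end{equation}
Suppose that $\nu_h\neq0$. We have $\partial\om_h/\partial\la_h=\e^2/(2\om_h)$. So, on a line parallel to the $h$-th axis, at most $2+C\e^2|\nu_h|/\om_h$ integers $k$ matter, and each excludes a length at most $C\gamma|\nu|^{-\tau}\om_h/|\nu_h|$. Summing over $\nu$, the non-Diophantine parameters have measure at most $C\gamma R^A=CR^{-A-1}$.

We now fix the scales. Let $B_0\ge1$ be the constant of Lemma \ref{Ldescent} in Appendix A, which does not depend on the choices below. Set
\begin{gather*}
p=4\tau+4,\qquad \alpha=\frac1{12p^2},\qquad c_1=\frac1{40(B_0+2)},\qquad c_*=\frac{\alpha c_1}{2B_0},\\
\varrho(L)=\tfrac14\gamma L^{-\tau},\qquad J(L)=R^AL\,\varrho(L)^{-2},\qquad
L_0=R^{c_1},\qquad L_{s+1}=L_s^\chi .
\end{gather*}
The constant $\chi$ is so large that
\begin{equation}\label{chi}
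J(L_s)+L_s^{d+2}\le L_{s+1}^\alpha\qquad\forall\,s\ge0 .
\end{equation}
Finally let $B=\chi^2+B_0+2$ and
\begin{gather*}
\sg_s=\sg(1+2^{-s}),\qquad \delta_s=\exp(-L_s^\alpha),\qquad T_s=\exp(L_s^{1-\alpha}),\\
\mathsf e_s=\exp\big(-R^{1/3}-L_s^{1-\alpha/2}\big),\qquad U_s=\exp\big((\log L_s)^{B}\big).
\end{gather*}
For $s\ge1$ let $\rho_s$ be a power of $2$ in $[U_s^{-3}/2,U_s^{-3}]$. We may assume that $\rho_0$ is a power of $2$, and that $\cK$ is a union of dyadic cubes of side $\rho_0$. Let $\cQ_0$ be the family of these cubes. We disregard the null set formed by the faces of all dyadic cubes.

We shall construct families $\cQ_s$ of dyadic cubes of side $\rho_s$, each contained in a cube of $\cQ_{s-1}$. Each cube of $\cQ_s$ carries a finitely supported symmetric $u_s(\la)$, holomorphic in the complex $\rho_s$-neighborhood of the cube and real for real $\la$, with
\begin{equation}\label{ind}
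\|F(u_s)\|_{\sg_s}\le\mathsf e_s,\qquad \|u_s-u_{s-1}\|_{\sg_{s-1}}\le\mathsf e_{s-1}^{1/2}.
\end{equation}
For $s=0$ only the first bound is required, and Lemma \ref{Lfirst} gives it. The potentials $V_s=G'(u_s)$ then satisfy
\begin{equation}\label{pot}
\|V_s\|_{\sg_s}\le C_V,\qquad \av{V_s}=\mu+\mathcal O(1/R),\qquad
\|V_{s'}-V_s\|_{\sg_{s'}}\le C\mathsf e_s^{1/2}\le T_s^{-3}
\end{equation}
for $s'\ge s$.

\subsection*{Parametrices}
We invert the linearized operator one column at a time. Let $H=\diag(q_y)-V$ act on sequences indexed by $\Gamma_0$, with $V$ acting by convolution. Let $\one_w$ be the unit sequence at $w$. A \emph{parametrix} of $H$, of type $(L,T,\sg')$ and error $\varkappa$, is a sequence $g$ supported in $\Lambda_{2L}$ with
\[
\|g\|_{\sg'}\le T,\qquad \|Hg-\one_0\|_{\sg'}\le\varkappa .
\]
Let $\|V\|_{\sg''}\le C_V$ and $\sg'\le\sg''$. There are two simple ways to obtain a parametrix.
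\begin{itemize}
\item[(P1)] If $|q_0|\ge8C_V$, then $g=\one_0/q_0$ has norm at most $1$ and error $1/8$.
\item[(P2)] Let $H_\Lambda$ be the restriction of $H$ to $\Lambda=\Lambda_L$. If $\|H_\Lambda^{-1}\|\le T$ on $\cA_{\sg''}$, then $g=H_\Lambda^{-1}\one_0$ has type $(L,T,\sg')$ and error $C_VTe^{-(\sg''-\sg')L}$.
\end{itemize}
Define
\[
H_s(\theta,k)=\diag\big(Q(\theta+\theta_y,k+k_y)\big)_{y\in\Gamma_0}-V_s .
\]
Thus $H_s(\theta_\ell,k_\ell)$ is $F'(u_s)$ with the site $\ell$ moved to the origin.

To each site $\ell$ with $N=|\ell|>N_0$ we attach a stage $s(\ell)$ and a type.
\begin{itemize}
\item[(I)] If $\log N<L_0^2$, then $s(\ell)=0$ and the type is $\big(R^{1/10},\exp((\log N)^{B_0+2}),2\sg\big)$.
\item[(II)] If $L_s^2\le\log N<L_{s+1}^2$, then $s(\ell)=s+2$ and the type is $(L_{s+2},T_{s+2},\sg_{s+3})$.
\end{itemize}
For $\la$ in a cube of $\cQ_{s(\ell)}$, we say that $\ell$ is \emph{good} at $\la$ if $H_{s(\ell)}(\theta_\ell,k_\ell)$ has a parametrix of this type with error $1/4$. Such a parametrix is supported in $\Lambda_N$ and has norm at most $\exp((\log N)^B)$. In range (I) its norm is also at most $\exp(R^{1/20})$. The following estimate is proved in Appendix C.

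\begin{lemma}\label{Lmeas}
Let $D=d+2A+2$ and $|\ell|>N_0$. The Diophantine $\la$ in the cubes of $\cQ_{s(\ell)}$ at which $\ell$ is not good form a set of measure at most $C|\ell|^{-D}$.
\end{lemma}

\subsection*{The inductive step}
Suppose that $\cQ_s$ and $u_s$ are given. A site in range (II) has $|\ell|>L_{s(\ell)+1}$. Hence all the sites with $N_0<|\ell|\le L_{s+1}$ have $s(\ell)\le s$, and their types have weight at least $\sg_s$. Divide the cubes of $\cQ_s$ into dyadic cubes of side $\rho_{s+1}$. We put such a cube in $\cQ_{s+1}$ if it contains a point $\la^*$ at which all these sites are good.

Fix the cube and $\la^*$. Let $g_\ell$ be the real part of the parametrix of $\ell$ at $\la^*$, translated to $\ell$. For symmetric $h=\Pi_{L_{s+1}}h$ define
\[
\cG h=\cG_0(\la^*)\Pi_{N_0}h+\mathrm{Sym}\sum_{|\ell|>N_0}\hat h_\ell\,g_\ell .
\]
Here $\mathrm{Sym}$ is the average over the symmetries; it has norm one and commutes with $F'(u_s)$. In the norm $\|\cdot\|_{\sg_s}$ we have $\|\cG\|\le U_{s+1}$. By \eqref{pot}, replacing $V_{s(\ell)}$ with $V_s$ adds less than $1/12$ to the error of each parametrix, and the same holds for $\cG_0$. So $\|F'(u_s)\cG-I\|\le1/3$ at $\la^*$.

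Now keep $\cG$ fixed, and let $\la$ vary in the complex $\rho_{s+1}$-neighborhood of the cube. The entries of $q$ on the support of $\cG h$ change by at most $(RL_{s+1})^C\rho_{s+1}$. By Cauchy's estimate, $V_s$ changes by at most $C\rho_{s+1}/\rho_s$. Both numbers are much smaller than $1/U_{s+1}$. Hence $\|F'(u_s)\cG-I\|\le1/2$ in the whole neighborhood.

On the ball $\|h\|_{\sg_s}\le4\mathsf e_s$, the map $h\mapsto h-F(u_s+\cG h)$ has Lipschitz constant at most $\frac12+CU_{s+1}^2\mathsf e_s\le\frac34$. Composed with $\Pi_{L_{s+1}}$, it is a contraction of this ball. Let $h$ be the fixed point, and put $u_{s+1}=u_s+\cG h$. Then
\[
\|u_{s+1}-u_s\|_{\sg_s}\le4U_{s+1}\mathsf e_s\le\mathsf e_s^{1/2},\qquad
\Pi_{L_{s+1}}F(u_{s+1})=0,\qquad \|F(u_{s+1})\|_{\sg_s}\le8\mathsf e_s .
\]
It follows that $\|F(u_{s+1})\|_{\sg_{s+1}}\le8\mathsf e_s\exp(-\sg2^{-s-1}L_{s+1})\le\mathsf e_{s+1}$. This proves \eqref{ind} for $s+1$.

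\subsection*{Conclusion}
Let $\cC$ be the set of Diophantine $\la$ which lie in a cube of $\cQ_s$ for every $s$. If a Diophantine $\la$ is discarded at some stage, then some site is not good at $\la$. There are at most $CN^{d-1}$ sites with $|\ell|=N$, so Lemma \ref{Lmeas} gives
\begin{equation}\label{final1}
\meas(\cK\setminus\cC)\le CR^{-A-1}+C\sum_{N>N_0}N^{d-1-D}\le R^{-A}.
\end{equation}
For $\la\in\cC$, the sequence $u_s$ converges in $\cA_\sg$ to a real symmetric $u$. Passing to the limit in each Fourier coefficient, we get
\begin{equation}\label{final2}
F(u)=0,\qquad \|u-\bar u\|_\sg\le C/R .
\end{equation}
By \eqref{dioph} the frequencies are rationally independent. By \eqref{final2} the coefficients $\hat u_{\be_i}$ are nonzero, so all the frequencies occur in $u$. In cases (a)--(c) we have obtained the following result.

\begin{theorem}\label{T1}
Let $f$ be real analytic near $0$, with $f(v)=\mathcal O(v^4)$. Let $n\ge2$ and $A\ge1$, and let $\cK$ be a compact subset of the cone $\cP_n$ of Lemma \ref{Lbif}. There are positive constants $\sg,c_*,C,R_0$ with the following property. Let $R\ge R_0$, and let the integers $j_1<\dots<j_n$ and the number $\e$ satisfy one of these conditions:
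\begin{itemize}
\item[(a)] $j_i\in\{-1,0,1\}$ and $\e=1/R$;
\item[(b)] \eqref{lac} holds and $\exp(-R^{c_*})\le\e\le1/R$;
\item[(c)] \eqref{lac} holds, $f$ and all the $j_i$ are odd, and $0<\e\le1/R$.
\end{itemize}
Then there is a Borel set $\cC\subset\cK$ with $\meas(\cK\setminus\cC)\le R^{-A}$ such that, for every $\la\in\cC$, problem \eqref{nlw} has a quasi-periodic solution
\[
v(t,x)=\e\,u(\om_1t+j_1x,\dots,\om_nt+j_nx)
\]
with the $n$ rationally independent frequencies $\om_i=\sqrt{j_i^2+\e^2\la_i}$. The function $u:\T^n\to\R$ is analytic, and
\[
\Big\|u-\sum_{i=1}^nr_i(\varphi_i)\Big\|_\sg\le\frac CR ,
\]
where the $r_i$ are the cnoidal waves of Lemma \ref{Lbif}.
\end{theorem}

\begin{corollary}
Let $I\subset(\pi/12,3/\pi)$ be a compact interval and $A\ge1$. Problem \eqref{nlw} has an analytic solution of the form \eqref{baldi}, with two independent frequencies, for all $(b,\e)\in I\times(0,\delta)$ outside a set of measure $\mathcal O(\delta^A)$.
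\end{corollary}

\begin{proof}
For $2^{-m}\le\e<2^{1-m}$ apply case (a) with $j=(0,1)$, $R=2^m$, $\la_1=(2^m\e)^2$ and $\la_2=b(2+b\e^2)\la_1$. For large $m$ these $\la$ lie in a fixed compact subset of $\cP_2$, and the excluded pairs $(b,\e)$ have measure $\mathcal O(2^{-m(A+1)})$. Then sum over $m$.
\end{proof}

\begin{remark}
In case (b) we may take $R\asymp(\log(1/\e))^{1/c_*}$. The derivatives of $v$ of order $m$ are $\mathcal O(\e R^{Am})$. So, for every $f$ and every $n$, these solutions accumulate at zero in $C^\infty$.
\end{remark}

\section{Standing waves}

Estimates \eqref{final1} and \eqref{final2} hold in case (d) as well. There a symmetric $u$ is odd and $2\pi$-periodic in $x$, so it satisfies \eqref{dir}. The parameters range in the cone
\[
\cP_n^{\mathrm D}=\{\la\in(0,\infty)^n:(\la,\la)\in\cP_{2n}\},
\]
which is open and contains $(1,\dots,1)$. Let $r_1,\dots,r_n$ be the first $n$ of the $2n$ waves that Lemma \ref{Lbif} assigns to $(\la,\la)$.

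\begin{theorem}\label{T2}
Let $f$ be odd and real analytic near $0$, with $f(v)=\mathcal O(v^5)$. Let $n\ge2$ and $A\ge1$, and let $\cK\subset\cP_n^{\mathrm D}$ be compact. There are constants $C,R_0$ with the following property. Let $R\ge R_0$, let $j_1,\dots,j_n$ be odd integers satisfying \eqref{lac}, and let $0<\e\le1/R$. Then there is a Borel set $\cC\subset\cK$ with $\meas(\cK\setminus\cC)\le R^{-A}$ such that, for every $\la\in\cC$, the problem
\[
v_{tt}-v_{xx}+v^3=f(v),\qquad v(t,0)=v(t,\pi)=0
\]
has an analytic quasi-periodic solution with the $n$ rationally independent frequencies $\om_i=\sqrt{j_i^2+\e^2\la_i}$. It satisfies
\[
\sup_{t,x}\Big|v(t,x)-\e\sum_{i=1}^n\big[r_i(\om_it+j_ix)-r_i(\om_it-j_ix)\big]\Big|\le\frac{C\e}R .
\]
\end{theorem}

\section{Appendix A. The first scale}

We use two standard facts.

\emph{Schur complements.} Let $W$ be a matrix acting on a weighted $\ell^1$ space, and let $S$ be a set of $M$ indices. The Schur complement on $S$ is
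\[
\cM=W_{SS}-W_{SS^c}W_{S^cS^c}^{-1}W_{S^cS}.
\]
We have $\det W=\det W_{S^cS^c}\det\cM$ and $\cM^{-1}=(W^{-1})_{SS}$. If $W_{SS^c}$, $W_{S^cS}$ and $W_{S^cS^c}^{-1}$ have norm at most $T\ge1$, then
\begin{equation}\label{schur}
\|W^{-1}\|\le CT^4(1+\|\cM^{-1}\|),\qquad
\|\cM^{-1}\|\le\frac{M\|\cM\|^{M-1}}{|\det\cM|}.
\end{equation}
The second bound is Cramer's rule. It holds for any weight, because conjugation by the weight does not change the determinant.

\emph{Minimum modulus.} Let $\phi$ be holomorphic in $|z|<8r$, with $r\le1/2$. Suppose that $|\phi|\le e^t$, and that $|\phi(z_0)|\ge e^{-t}$ for some $|z_0|\le2r$, where $t\ge1$. By Jensen's formula, $\phi$ has at most $Ct$ zeros in $|z|\le4r$. Dividing them out and using Harnack's inequality, we get, for $0<\delta\le r$,
\begin{equation}\label{minmod}
|\phi(z)|\ge\delta^{Ct}\quad\text{if $|z|\le r$ and $z$ is at distance at least $\delta$ from these zeros.}
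\end{equation}

We also note that, for real $\theta,k$ and $\eta>0$,
\begin{equation}\label{top}
|Q(\theta+\ii\eta,k)|\ge\eta\max\{|k|,\ \e^2|\theta|,\ \e^2\eta\}.
\end{equation}
So the linearized operator is easy to invert far from the real axis. The next lemma carries this information to the real axis. The distance shrinks by a factor $e^t$, while the exponent in the resulting bound is only a power of $t$.

\begin{lemma}\label{Ldescent}
There is a constant $B_0\ge1$ with the following property. Let $\la\in\cK$, $\theta,k\in\R$, $\eta>0$, and $\Lambda=\Lambda_L$ with $L\le R^{1/10}$. For $|z|<8$ consider the matrix on $\Lambda$
\[
H_\Lambda(z)=\diag(q_y(z))-V(z),\qquad q_y(z)=Q(\theta+\theta_y+t_y\eta z,\,k+k_y),
\]
where $t_y\in[\frac12,2]$, and $V$ is holomorphic with $\|V\|_{3\sg}\le C_V$. Matrix norms are taken on $\cA_{3\sg}$. Suppose that $\|H_\Lambda(\ii)^{-1}\|\le C$, and that $|q_y'(z)|\le e^t$ with $t\ge\log R$. Put $r=e^{-t}$.

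Then $\det H_\Lambda$ has at most $t^{B_0}$ zeros in $|z|\le4r$. If $0<\delta\le r$, and $|z|\le r$ is at distance at least $\delta$ from these zeros, then
\[
\log\|H_\Lambda(z)^{-1}\|\le t^{B_0}\log(1/\delta).
\]
The constant $C$ in the hypothesis affects only how large $R$ must be.
\end{lemma}

\begin{proof}
\emph{Step 1: a determinant of bounded size.} Let
\[
S=\{y\in\Lambda:|q_y(0)|\le128C_V\},\qquad
\Sigma=\{|z|<8,\ \operatorname{Im}z>|z|/8\}.
\]
By Lemma \ref{Llac}(ii), $\#S\le M_0$. Each $q_y$ is a quadratic polynomial with real roots. Therefore $|q_y(z)|\ge|q_y(0)|/64$ on $\Sigma$, and $|q_y(z)|\le81|q_y(\ii)|$ for $|z|<8$. For $y\notin S$ we have $|q_y|\ge2C_V$ on $\Sigma\cup\{|z|<8r\}$. On this set the Schur complement $\cM(z)$ on $S$ is given by a Neumann series. The matrix
\[
\widetilde\cM(z)=\cM(z)\,\diag\big(1+|q_w(\ii)|\big)^{-1}_{w\in S}
\]
is bounded, and so is $\phi=\det\widetilde\cM$. The identity $qH_\Lambda^{-1}=I+VH_\Lambda^{-1}$ on $\Lambda$ shows that $\widetilde\cM(\ii)^{-1}$ is bounded, so $|\phi(\ii)|\ge c$. By \eqref{schur}, $\|H_\Lambda^{-1}\|\le C/|\phi|$. In view of \eqref{minmod}, it suffices to find $|z_0|\le2r$ with $|\phi(z_0)|\ge\exp(-t^{B_0-1})$.

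\emph{Step 2: truncations.} For $m\ge1$ let $S_m$ be the set of points of $\Lambda$ within distance $m$ of $S$. Define $\phi_m$ in the same way as $\phi$, with $S_m$ in place of $\Lambda$. The terms dropped from the Neumann series correspond to paths of length greater than $m$. Hence
\begin{equation}\label{trunc}
|\phi-\phi_m|\le Ce^{-3\sg m}\qquad\text{on }\Sigma .
\end{equation}

We claim that there are at most $2(2d+1)M_0$ \emph{critical radii} $\bar\rho\ge0$, independent of $m$, such that every root of every $q_y$, $y\in S_m$, has modulus in one of the intervals
\begin{equation}\label{window}
[\bar\rho/C,\ Cm\bar\rho].
\end{equation}
Fix $w\in S$. One root of $q_{w+y}$ has modulus $\asymp|\xi+a(y)|/(\e^2\eta)$, where $\xi\in\R$ does not depend on $y$. Let $y^*$ minimize $|\xi+a(y)|$ over $|y|\le2L$, and call the minimum $\xi_0$. For $|y|\le\min\{m,2L\}$, the triangle inequality gives
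\[
|\xi+a(y)|\asymp\max\{\xi_0,|a(y-y^*)|\}.
\]
If $y\ne y^*$, then $|a(y-y^*)|\asymp a_i|y_i-y_i^*|\neq0$ for some $i$, by Lemma \ref{Llac}(i). The last quantity is comparable to $a_i|y_i^*|$ if $|y_i^*|\ge2m$, and it lies in $[a_i,3ma_i]$ otherwise. So we take as critical radii the numbers $\xi_0$, $a_i$ and $a_i|y_i^*|$, divided by $\e^2\eta$. The other root is treated in the same way, with $b$ in place of $a$. This proves the claim.

If no root of $q_y$ has modulus between $|z|/2$ and $2|z|$, then $|q_y(z)|\ge|q_y(0)|/4$. Enlarge the constant in \eqref{window} accordingly. Then $\phi_m$ is holomorphic and bounded on every \emph{full annulus} in $|z|<8$ whose radii avoid the intervals \eqref{window}. Dividing by a constant, we assume that $|\phi|\le1$ and $|\phi_m|\le1$.

\emph{Step 3: the descent.} For $r\le\rho\le1$ put
\[
\Phi(\rho)=1-\log\max_{|z-\ii\rho|\le\rho/4}|\phi(z)| .
\]
Then $\Phi(1)\le C\le t$. The two-constants theorem in $\Sigma$ gives $\Phi(\rho')\le C\Phi(\rho)$ for $\rho/2\le\rho'\le\rho$, with an absolute constant. By iteration,
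\begin{equation}\label{harnack}
\Phi(\rho')\le C(\rho/\rho')^C\,\Phi(\rho)\qquad(\rho'\le\rho).
\end{equation}
Given $\rho\in(r,1]$, let $\rho'$ be the largest among $r$ and the critical radii smaller than $\rho$. We show that
\begin{equation}\label{jump}
\Phi(\rho')\le(t\,\Phi(\rho))^{C}
\end{equation}
with an absolute exponent. Choose $m=\lceil t^2\Phi(\rho)\rceil$. Put $\rho_+=\rho/C'$ and $\rho_-=C'm\rho'$, where $C'$ is a large constant. If $\rho_->\rho_+/2$, then \eqref{jump} follows from \eqref{harnack}.

Otherwise $\phi_m$ is holomorphic and bounded by $1$ in $\rho_-/2<|z|<3\rho_+$. By \eqref{harnack} and \eqref{trunc}, we have $|\phi_m|\ge\exp(-C\Phi(\rho))$ at some point of the disc $|z-\ii\rho_+|\le\rho_+/4$. Since $\log(\rho_+/\rho_-)\le t$, the three circles theorem between the radii $\rho_-$ and $2\rho_+$ gives
\[
\max_{|z|=\rho_-}|\phi_m|\ge\exp(-Ct\,\Phi(\rho)).
\]
By the two-constants theorem in $\rho_-/2<|z|<2\rho_-$, a bound of the same form holds for the maximum over $|z-\ii\rho_-|\le\rho_-/4$. By the choice of $m$, the error in \eqref{trunc} is much smaller than this bound. Hence $\Phi(\rho_-)\le Ct\,\Phi(\rho)$. Applying \eqref{harnack} from $\rho_-$ to $\rho'$, we get \eqref{jump}.

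Starting at $\rho=1$, we reach $r$ after at most $2(2d+1)M_0+1$ applications of \eqref{jump}. So $\Phi(r)\le t^{B_0-2}$, with $B_0$ depending only on $d$ and $M_0$.
\end{proof}

\section{Appendix B. Small divisors}

In this appendix $\la$ is a fixed Diophantine parameter, and $s$ ranges over the stages at which $V_s(\la)$ is defined. An \emph{$s$-parametrix} is a parametrix of type $(L_s,T_s,\sg_{s+1})$ and error $\frac14-2^{-s-3}$.

\begin{proposition}
For every admissible $k$ there is a set $Z_s(k)\subset\Cx$ of at most $L_s^{d+1}$ points with the following property. On every disc with real center and radius at most $\delta_s^{1/3}$, at distance at least $\delta_s$ from $Z_s(k)$, the operator $H_s(\theta,k)$ has an $s$-parametrix which is holomorphic in $\theta$.

For $|k|\ge J(L_s)$ the set consists of the two points $\pm\e^{-2}k+\zeta_\pm(k)$. The functions $\zeta_\pm$ are holomorphic for complex $|k|\ge J(L_s)$, and
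\begin{equation}\label{zeta}
\zeta_\pm(k)=\pm\frac{\av{V_s}}{2k}+\mathcal O\Big(\frac1{\varrho(L_s)|k|^2}\Big).
\end{equation}
\end{proposition}

The proof occupies the rest of this appendix.

\subsection*{Large momenta}
Let $|k|\ge J(L_s)$, $\varrho=\varrho(L_s)$ and $\Lambda=\Lambda_{L_s}$. Put $\theta=\e^{-2}k+z$ with $|z|\le2\varrho$; the other sign is analogous. The diagonal entries are
\[
q_y=\big(2k+\e^2z+a(y)\big)\big(z+\e^{-2}b(y)\big).
\]
For $0\ne y\in\Lambda$ we have $\e^{-2}|b(y)|\ge4\varrho$. This is \eqref{dioph} if $\nu_y\ne0$, and it is obvious if $\nu_y=0$. Hence
\begin{equation}\label{isol}
|q_y|\ge|k|\varrho\ge R\qquad(0\ne y\in\Lambda).
\end{equation}
The Schur complement on $\{0\}$ is holomorphic in $(z,k)$ and equals
\[
\cM=2kz+\e^2z^2-\av{V_s}+\mathcal O\big(1/(|k|\varrho)\big).
\]
By Rouch\'e's theorem it has exactly one zero $\zeta_+(k)$, which is holomorphic in $k$ and satisfies \eqref{zeta}. By the minimum principle, $|\cM|\ge c|k||z-\zeta_+(k)|$. So $\|H_\Lambda^{-1}\|\le C/\delta_s$ on $\cA_{\sg_s}$ when $|z-\zeta_+|\ge\delta_s$, and (P2) applies. If the center of the disc is at distance at least $\varrho$ from both points $\pm\e^{-2}k$, then (P1) applies.

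\subsection*{The case $s=0$}
Let $|k|<J(L_0)$ and $\Lambda=\Lambda_{L_0}$. Let $Z_0(k)$ be the zero set of the determinant of $H_0(\theta,k)$ restricted to $\Lambda$. This is a polynomial in $\theta$ of degree $2\#\Lambda\le L_0^{d+1}$.

Let $\theta$ be the center of the disc. If $\e^2|\theta|\ge2J(L_0)$, we use (P1). Otherwise we apply Lemma \ref{Ldescent} with $t_y=1$, taking $\eta=R/\e$ in cases (a), (b) and $\eta=R$ in cases (c), (d). By \eqref{top} we have $|q_y(\ii)|\ge R$; in cases (c), (d) this uses that the momenta are odd, hence nonzero. Also $|q_y'|\le\eta R^C\le e^t$ with $t=2R^{c_*}$. This is the only place where the lower bound on $\e$ in case (b) is used.

We have $t^{B_0}\le CL_0^{\alpha/2}$. So the disc corresponds to a subset of $|z|\le e^{-t}$, and we may take $\delta=\delta_0/\eta$. The lemma gives $\|H_\Lambda^{-1}\|\le\exp(L_0^{2\alpha})\le T_0$, and (P2) applies.

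\subsection*{The change of scale}
Assume the Proposition at stage $s$. In the next two lemmas
\[
s'\in\{s+1,s+2\},\qquad P=L_{s'},\qquad r=\delta_s^{1/2},
\]
$\theta$ is real, $k$ is admissible, and $|k|,\ \e^2|\theta|\le3J(P)$. Note that $r$ is smaller than any fixed power of $1/P$. The resonant set is
\[
S=\{w\in\Lambda_P:\dist(\theta+\theta_w,\,Z_s(k+k_w))\le9r\}.
\]

\begin{lemma}\label{Lcount}
$\#S\le P^{1-4\alpha}$.
\end{lemma}

\begin{proof}
By \eqref{dioph}, two elements of $S$ with the same momentum cannot be close to the same point of $Z_s$. By \eqref{chi}, at most $3P^{1/2+\alpha}$ elements have $|k+k_w|\le P^{1/2}$. For the others, $Z_s$ is described by \eqref{zeta}. We consider those close to the point with sign $+$; the other sign is analogous.

Suppose that $p+1$ of them, $w_0,\dots,w_p$, have their momenta $k_i=k+k_{w_i}$ in an interval of length $P^{6\alpha}$. The $k_i$ are distinct, $P^{1/2}\le|k_0|\le P^C$, and
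\[
\theta+\theta_{w_i}-\e^{-2}k_i=\zeta_+(k_i)+\mathcal O(r).
\]
Let $\Delta=\prod_{i<l}|k_i-k_l|\le P^{1/2}$ and $n_i=\Delta/\prod_{l\ne i}(k_i-k_l)$. The $n_i$ are integers, $|n_i|\le\Delta$, and $\sum n_i=0$. Multiplying by $n_i$ and summing, we get
\begin{equation}\label{divdiff}
\e^{-2}(\om\cdot\nu^*-k^*)=\Delta\big(\zeta_+[k_0,\dots,k_p]+\mathcal O(r)\big),
\end{equation}
where $k^*\in\Z$, $\nu^*\in\Z^n$, $|\nu^*|\le P^2$, and the brackets denote the divided difference. We use \eqref{zeta}, and estimate its remainder by Cauchy's formula on the circle of center $k_0$ and radius $|k_0|/2$:
\[
\zeta_+[k_0,\dots,k_p]=\frac{(-1)^p\av{V_s}}{2k_0\cdots k_p}+\mathcal O\big(P^\alpha|k_0|^{-p-2}\big).
\]
Since $\av{V_s}\ge c$, this has modulus $\asymp|k_0|^{-p-1}$. So the right side of \eqref{divdiff} is nonzero, and its modulus is at most $CP^{-p/2}=CP^{-2\tau-2}$. By \eqref{dioph}, the left side is zero or has modulus at least $\gamma P^{-2\tau}\ge P^{-2\tau-1}$. This is a contradiction.

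The momenta range in an interval of length $2R^AP\le2P^{1+\alpha}$. Therefore $\#S\le3P^{1/2+\alpha}+6pP^{1-5\alpha}\le P^{1-4\alpha}$.
\end{proof}

\begin{lemma}\label{Lstep}
Let $H(z)=\diag(q_y(z))-V(z)$ be holomorphic for $|z|<8r$, with
\[
|q_y(z)-Q(\theta+\theta_y+z,k+k_y)|+\|V(z)-V_s\|_{\sg_{s'}}\le T_s^{-2}\qquad(y\in\Lambda_{2P}).
\]
There is a set of at most $P$ points such that, for $|z|\le r$ at distance at least $\delta_{s'}$ from it, $H(z)$ has a parametrix of type $(L_{s'},T_{s'},\sg_{s'+1})$ and error $1/8$, holomorphic in $z$.
\end{lemma}

\begin{proof}
For $w\in\Lambda_P\setminus S$, let $g_w(z)$ be the holomorphic $s$-parametrix of $H_s(\theta+\theta_w+z,k+k_w)$ on $|z|<8r$, translated to $w$. Since $PL_s^{d+1}\delta_s$ is much smaller than $r$, there is $z_0\in(-r,r)$ such that $\theta+\theta_w+z_0$ is at distance at least $2\delta_s$ from $Z_s(k+k_w)$ for all $w\in S$. For $w\in S$, let $g_w$ be the translated $s$-parametrix at $z_0$; it does not depend on $z$.

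Define $\cG(z)\one_w=g_w$ for $w\in\Lambda_P$, and $W(z)=\Pi_PH(z)\cG(z)$. We use operator norms on $\cA_{\sg_{s'}}$. We have $\|\cG\|\le T_s$. Also $\|H\cG\|\le T_s$, because $H(z)-H(z_0)$ has norm at most $P^Cr+2T_s^{-2}$ on sequences supported in $\Lambda_{2P}$.

For all $z$, the columns of $W-I$ outside $S$ form a matrix of norm at most $1/2$. So the Schur complement $\cM(z)$ of $W$ on $S$ is holomorphic, and $\|\cM\|\le2T_s$. At $z_0$ we have $\|W-I\|\le1/2$, hence $\|\cM(z_0)^{-1}\|\le2$. By Lemma \ref{Lcount} and \eqref{chi}, we can apply \eqref{minmod} to $\det\cM$ with $t=P^{1-3\alpha}$. There are at most $Ct\le P$ zeros. At distance at least $\delta_{s'}$ from them, \eqref{schur} gives
\[
\|W(z)^{-1}\|\le\exp(CP^{1-2\alpha}).
\]
Put $g=\cG W^{-1}\one_0$. It is supported in $\Lambda_{2P}$, and both $g$ and $Hg$ have $\sg_{s'}$-norm at most $T_{s'}$. Since $\Pi_PHg=\one_0$,
\[
\|Hg-\one_0\|_{\sg_{s'+1}}\le T_{s'}\exp(-\sg2^{-s'-1}P)\le\tfrac18 .\qedhere
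\]
\end{proof}

We can now prove the Proposition at stage $s+1$, for $|k|<J(L_{s+1})$. For each $\zeta\in Z_s(k)$ with $\e^2|\operatorname{Re}\zeta|\le3J(L_{s+1})$, apply Lemma \ref{Lstep} to $H_{s+1}(\operatorname{Re}\zeta+z,k)$; this is allowed by \eqref{pot}. Let $Z_{s+1}(k)$ consist of all the resulting points $\operatorname{Re}\zeta+z$. There are at most $L_s^{d+1}L_{s+1}\le L_{s+1}^2$ of them.

Consider a disc as in the Proposition, with center $\theta$. If $\e^2|\theta|\ge2J(L_{s+1})$, we use (P1). If $\dist(\theta,Z_s(k))\ge2\delta_s$, we keep the $s$-parametrix; the change of potential adds at most $T_s^{-2}\le2^{-s-4}$ to its error. In the remaining case the disc lies within distance $r$ of one of the points $\operatorname{Re}\zeta$, and Lemma \ref{Lstep} gives the parametrix. \qed

\section{Appendix C. The measure estimate}

We prove Lemma \ref{Lmeas}. Fix $\ell=(\nu,k)$, $N=|\ell|$, and a cube of $\cQ_{s(\ell)}$. Let $E$ be the set of Diophantine points of the cube at which $\ell$ is not good. It is a Borel set, because being good is a closed condition.

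We show that each $\la^0\in E$ lies in an open segment, parallel to a coordinate axis and of length at most $C\rho_{s(\ell)}$, in which $E$ has relative measure at most $CN^{-D}$. This suffices. Indeed, on each line a finite family of such segments has a subfamily with the same union and overlap at most two. Fubini's theorem, applied in each of the $n$ directions, then shows that $E$ has relative measure at most $CN^{-D}$ in the cube.

Below, $\om$ and $\theta_y$ are evaluated at $\la^0$. By (P1) we have $|q_\ell|<8C_V$, so
\begin{equation}\label{shell}
\big||\om\cdot\nu|-|k|\big|\le C\e .
\end{equation}
We shall choose an index $h$ and a number $\eta>0$, and replace $\om_h$ by $\om_h+\e^2\eta z/\nu_h$. The diagonal entries around $\ell$ become
\begin{equation}\label{line}
q_y(z)=Q(\theta_\ell+\theta_y+t_y\eta z,\,k+k_y),\qquad t_y=1+(\nu_y)_h/\nu_h .
\end{equation}
Real values of $z$ parametrize a segment in the direction $\la_h$, with bounded distortion.

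\subsection*{Range \textup{(II)}}
Let $L_s^2\le\log N<L_{s+1}^2$ and $P=L_{s+2}$. We first check that $N\le CR^A|\nu|$. Only case (d) needs an argument. There $k-j\cdot\nu=2\sum m_ij_i$ with integers $m_i$, and we can arrange $0\le m_i<j_1$ for $i\ge2$. So $N\le|\nu|+C(|k-j\cdot\nu|+j_n)$. The claim follows from \eqref{shell}, which also shows that $\nu\neq0$.

Choose $h$ with $|\nu_h|$ maximal, so that $|\nu_h|\ge N^{9/10}$, and take $\eta=1$. For $|z|\le1$, the parameter $\la$ moves by at most $N^{-4/5}$. Since $\rho_{s+2}\ge N^{-1/10}$, the potential $V_{s+2}$ is holomorphic in $z$ and moves by at most $N^{-1/2}$.

Suppose that $|k|<J(P)$. Replacing $t_y$ by $1$ in \eqref{line} changes the entries on $\Lambda_{2P}$ by at most $N^{-1/2}\le T_s^{-3}$. By \eqref{pot} and \eqref{shell}, Lemma \ref{Lstep} applies with $s'=s+2$. So $\ell$ is good on the segment $|z|<\delta_s^{1/2}$, outside a set of relative measure at most $P\delta_{s+2}\delta_s^{-1/2}$.

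Suppose that $|k|\ge J(P)$. Then $\theta_\ell=\pm\e^{-2}k+\mathcal O(1/|k|)$. For $|z|\le\varrho(P)$, estimate \eqref{isol} holds on $\Lambda_P$, and the Schur complement on $\{0\}$ is $\pm2kz+\mathcal O(1)$. As in Appendix B it has one zero, and (P2) shows that $\ell$ is good at distance at least $\delta_{s+2}$ from that zero. The excluded relative measure is at most $\delta_{s+2}/\varrho(P)$.

In both cases the bound is at most $\delta_{s+2}^{1/2}$. This is smaller than $N^{-D}$, because $P^\alpha\ge L_{s+1}^4\ge(\log N)^2$.

\subsection*{Range \textup{(I)}}
Let $L=R^{1/10}$ and $\Lambda=\Lambda_L$. We shall choose $h$ with $|\nu_h|\ge2L$, and take
\[
\eta=c_0|\nu_h|/\om_h .
\]
The constant $c_0$ is so small that $\la$ stays in the domain of $u_0$ for $|z|<8$. Then $t_y\in[\frac12,2]$ and $|q_y'|\le N^C$.

Suppose that $\|H_\Lambda(\ii)^{-1}\|\le C$. We apply Lemma \ref{Ldescent} with $t=C\log N$ and $\delta=e^{-t}N^{-D-1}$. On the segment $|z|<e^{-t}$, outside a set of relative measure $N^{-D}$, we get
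\[
\|H_\Lambda^{-1}\|\le\exp\big((\log N)^{B_0+2}\big)\le\exp(R^{1/20}),
\]
and $\ell$ is good by (P2). It remains to choose $h$ so that $H_\Lambda(\ii)^{-1}$ is bounded. This is possible except in one situation, which we treat directly at the end.

Write $\ell+y=(\nu',k')$ for $y\in\Lambda$. By \eqref{top},
\begin{equation}\label{sweep}
|q_y(\ii)|\ge\tfrac14\eta\max\{|k'|,\ |\om\cdot\nu'|,\ \e^2\eta\}.
\end{equation}
If the right side is at least $cL^2$ for every $y$, a Neumann series bounds $H_\Lambda(\ii)^{-1}$.

\emph{Case} (a). Take $|\nu_h|$ maximal, so that $|\nu_h|\ge R^{1/2}/3$. If $j_h=0$, then $\e^2\eta^2\asymp\nu_h^2$. If $j_h=\pm1$, then $\eta\asymp|\nu_h|$, and the maximum in \eqref{sweep} is at least $1$. Indeed, if $k'=0$, then both wave numbers $\pm1$ occur, and the corresponding components of $\nu'$ both equal $\nu'_h$; hence $|\om\cdot\nu'|\ge2|\nu_h'|-C\e|\nu_h|\ge1$. So $|q_y(\ii)|\ge cL^2$ for all $y$.

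In cases (b)--(d) put $\kappa=\max_i|\nu_i|/j_i$.

\emph{Cases} (b)--(d) \emph{with $\kappa<L^2$.} Here $\om\cdot\nu=j\cdot\nu+\mathcal O(\e^2L^2)$, so \eqref{shell} forces $k=\pm j\cdot\nu$. Hence $|\nu|=N$. Take $|\nu_h|$ maximal. Let $m\ge h$ be the last index with $\nu'_m\neq0$. By \eqref{lac},
\[
\sum_{i<m}j_i|\nu_i'|\le2L^2\sum_{i<m}j_i^2\le2nL^2j_m/R .
\]
Thus $|\om\cdot\nu'|\ge j_m/2\ge j_h/2$, and $|q_y(\ii)|\ge c|\nu_h|\ge cL^2$ for all $y$.

\emph{Cases} (b)--(d) \emph{with $\kappa\ge L^2$.} Take $h$ with $|\nu_h|/j_h=\kappa$. Then $\eta\asymp\kappa$, and $|q_y(\ii)|\ge cL^2$ whenever $k'\ne0$. This settles cases (c) and (d), where $k'$ is odd.

We are left with case (b), when some $w\in\Lambda$ has $k'=0$. By \eqref{lac} there is only one such $w$. At $z=\ii$, the Schur complement on $\{w\}$ is $q_w-\mu+\mathcal O(L^{-2})$. If $\e\kappa\ge C_1$, with $C_1$ large, it is bounded away from zero, because $|q_w(\ii)|\ge c\e^2\kappa^2$. If $\e\kappa<C_1$, then $j\cdot\nu'=0$ gives, on the domain of $u_0$,
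\[
q_w=\psi(\la)^2+\mathcal O(\e^2),\qquad \psi(\la)=\e\sum_i\frac{\nu_i'\la_i}{2j_i}.
\]
The linear form $\psi$ has bounded coefficients. If $|\psi^2-\mu|\ge\mu/4$ at $\la^0$, we replace $c_0$, for this point only, by a smaller constant depending on $C_1$. The Schur complement at $z=\ii$ is then again bounded away from zero.

Finally, suppose that $\e\kappa<C_1$ and $|\psi^2-\mu|<\mu/4$ at $\la^0$. Since $\mu$ is homogeneous of degree one,
\[
\la\cdot\nabla(\psi^2-\mu)=2\psi^2-\mu\ge\mu/2\qquad\text{at }\la^0 .
\]
So some partial derivative of $\psi^2-\mu$ has modulus at least $c$. In a complex neighborhood of $\la^0$ of fixed size we have $|\psi|\asymp1$. There, for $y\ne w$,
\[
b(\ell+y)=\e\psi+\mathcal O(\e^2L),\qquad |a(\ell+y)|\ge1,
\]
and hence $|q_y|\ge c/\e\ge cR$. The Schur complement on $\{w\}$ is therefore $\psi^2-\mu+\mathcal O(1/R)$ in that neighborhood. By Cauchy's estimate, its derivative along a coordinate segment of fixed length through $\la^0$ has modulus at least $c$. Outside a subset of relative measure $CN^{-D}$ of this segment, the Schur complement has modulus at least $N^{-D}$. There $\|H_\Lambda^{-1}\|\le CN^D$, and $\ell$ is good by (P2). \qed

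\end{document}
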